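# Every tilted Ising interface is rough: one temperature threshold for all slopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** At low temperature, the interface of the 3D Ising model is rigid when it is parallel to a coordinate plane (Dobrushin, 1972), and it is expected to be rough in every other direction. Laslier and Lubetzky recently proved a Gaussian free field (GFF) limit when both components of the slope are nonzero, below a temperature that depends on the slope. This left out the slopes $(\theta,0)$, whose ground states are staircases, and it did not exclude rigid tilted directions at any one temperature. We show that there is an absolute constant $\beta_0$ such that, for $\beta>\beta_0$ and *every* direction other than the coordinate axes, the interface on a suitably shaped torus converges to a GFF and has logarithmic variance. The proof writes the interface exactly as a Grassmann integral close to a domino model, and analyzes it by a self-contained renormalization argument that is uniform in the slope.

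## 1. Introduction

The Ising model on a finite graph gives a spin configuration $\sigma$ the probability
$$\mathbb P_\beta(\sigma)\propto\exp\big(-\beta\,\#\{x\sim y:\sigma_x\ne\sigma_y\}\big).$$
On $\mathbb Z^3$, each disagreeing bond is drawn as its dual unit square, a *plaquette*. Boundary conditions that are plus on one side of a plane $\mathbf n^\perp$ and minus on the other force a surface of plaquettes across the system. Dobrushin [4] proved that this interface is rigid at large $\beta$ when $\mathbf n$ is a coordinate axis. For all other $\mathbf n$ it is expected to be rough, with a GFF scaling limit.

At $\beta=\infty$, if no coordinate of $\mathbf n$ vanishes, the interface is a random lozenge tiling and the GFF limit is classical [11, 12]. At finite $\beta$, Sheffield [18] proved qualitative roughness of the Solid-On-Solid (SOS) approximation at non-integer slopes. Laslier and Lubetzky [15] obtained the GFF limit for SOS with an added potential, using the renormalization analysis of Giuliani, Mastropietro and Toninelli [8, 9]. In [16] they removed the potential and treated the Ising model itself, for each $\mathbf n$ with nonzero coordinates and $\beta>\beta_0(\mathbf n)$.

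Two gaps remained.

- If one coordinate of $\mathbf n$ vanishes, as for the $(011)$ interface, the ground states are staircases with $\sqrt N$ fluctuations, and there is no liquid tiling to perturb. Whether this behavior survives at positive temperature is posed as an open problem in [15, §1.3], already for SOS; see also [2].
- The tiling model degenerates near these directions and near the axes. At any given temperature, the known results therefore leave room for rigid tilted directions.

We close both gaps.

By symmetry, assume $n_3\ge n_1\ge n_2\ge0$ and $n_1+n_2+n_3=1$. Call $\mathbf n$ *tilted* if $n_1>0$. The projection $\mathbf x\mapsto\bar{\mathbf x}$ along $\mathbf d=(1,1,1)$ maps $\mathbb Z^3$ onto a triangular lattice $\mathbb T$, and its fibers are called *columns*. Given $N$ and periods $\mathbf v_1,\mathbf v_2\in\mathbb Z^3$, consider the Ising model on $\mathbb Z^3/\langle\mathbf v_1,\mathbf v_2,N^3\mathbf d\rangle$, with spins that change sign under the last translation. Let $\mathbb T_N=\mathbb T/\langle\bar{\mathbf v}_1,\bar{\mathbf v}_2\rangle$.

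A *contour* is a connected component of plaquettes, where plaquettes sharing a vertex are adjacent. With high probability exactly one contour does not bound a set of sites, and it has at most $2|\mathbb T_N|$ plaquettes (Lemma 2.1). This is the interface $I$. Erase the other contours and lift $I$ to $\mathbb Z^3$, with plus spins below it. In the column above $x\in\mathbb T$, let the plus spins slide down, and let $h(x)$ be one third of the coordinate sum of the highest one. Subtracting an affine function from $h$ gives a periodic function $h^\circ$ of average zero. On the exceptional event we set $h^\circ=0$.

### 1.1. Main results

**Theorem 1.** *There are absolute constants $\beta_0,C$ such that, for every $\beta>\beta_0$ and every tilted $\mathbf n$, there exist an invertible linear map $T:\mathbf d^\perp\to\mathbb R^2$ and a positive definite quadratic form $\Lambda$ with the following property. Suppose that*
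$$|\mathbf n\cdot\mathbf v_i|\le1,\qquad T\bar{\mathbf v}_i/N\to e_i\qquad(i=1,2),\tag{1.1}$$
*and use the basis $\bar{\mathbf v}_1,\bar{\mathbf v}_2$ to view $\mathbb T_N$ inside $\mathbb R^2/\mathbb Z^2$. Then for every smooth $f$, as $N\to\infty$,*
$$\frac1{|\mathbb T_N|}\sum_x f(x)h^\circ(x)\ \xrightarrow{\ \mathrm d\ }\ \mathrm{Normal}\Big(0,\sum_{k\in2\pi\mathbb Z^2\setminus0}\frac{|\hat f(k)|^2}{\Lambda(k)}\Big).$$
*Moreover, $\big|\Lambda(k)-\pi|k|^2\big|\le Ce^{-\beta/8}|k|^2$.*

**Corollary 2.** *In the same setting, with $|x|$ the distance to the origin in $\mathbb T_N$,*
$$\operatorname{Var}\big(h^\circ(x)-h^\circ(0)\big)=\Big(\frac1{\pi\sqrt{\det\Lambda}}+o(1)\Big)\log|x|\qquad\text{as }|x|\to\infty,$$
*uniformly in $N$. The prefactor is $\pi^{-2}+O(e^{-\beta/8})$, uniformly in $\mathbf n$.*

**Remark 1.1.** Both results also hold for SOS, that is, for the law proportional to $e^{-\beta|I|}$ on graphs over a coordinate plane, when the vertical axis is the first or the third one. This includes every slope $(\theta,0)$. In §2 one simply omits the decorations, and the tiles containing a backward plaquette dual to the vertical axis.

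**Remark 1.2.** The map $T$ is explicit (§3). When $n_2=0$, it makes the torus longer along the steps than across them, by a factor of order $e^\beta/n_1$. Condition (1.1) is a restriction: unlike [16], we treat neither $N\times N$ tori nor the full-plane limit. The shape of the torus matters only in Lemma 7.2(b).

### 1.2. Proof ideas

*An exact representation* (§2). We do not approximate the interface by a tiling. Counted with signs, its plaquettes cover each triangle of $\mathbb T$ exactly once, so it is a dimer configuration with local defects. This is Dobrushin's wall decomposition, taken along the diagonal. A defect need not be tileable, but it is always a small Grassmann monomial with a local sign, as for the non-planar dimers of [10].

One defect is not small near the staircase directions: a kink pointing backward. We turn it into a fourth type of dimer, so that the reference model is a domino model, which is liquid in every tilted direction. That kinks on a staircase move like free fermions is an old idea in physics [14].

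*Two regimes* (§3–4). Near an axis, the two zeros of the dispersion relation almost merge. We first integrate parabolic scales, where the interaction is irrelevant, and then conical ones. This two-regime scheme is that of [3, 6].

*The marginal couplings* (§5–6). At conical scales, one must show that the marginal couplings do not drift. The argument of Benfatto and Mastropietro [1], used in [8, 9], does so through Ward identities for a continuum reference model. We use Ward identities directly. There are four chiral currents and only two densities, so a plane of currents has no density component. This plane is essentially preserved by the flow, and the marginal couplings are its coordinates. The same plane yields the GFF (§7), where we fix the slope by Fourier inversion as in [15].

### 1.3. Open problems

It would be natural to extend Theorem 1 to arbitrary tori and to boxes. Roughness in every tilted direction should also hold for all $\beta>\beta_c$, which is beyond a perturbative method.

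## 2. The interface as a Grassmann integral

Set $\tau=e^{-\beta}$. Throughout, $C'$ denotes constants that may depend on $\beta$ and $\mathbf n$, but not on $N$ or on the scale. The constants $C$ depend on none of these.

### 2.1. Reduction to a single interface

**Lemma 2.1.** *There is a real translation-invariant function $\Psi$ on finite connected sets $D$ of plaquettes, with $|\Psi(D)|\le(C\tau)^{|D|}$, such that the law of $I$ modulo translations by $\mathbf d$ is within total variation distance $e^{-\sqrt N}$ of the law*
$$\mathbb P(I)\propto\tau^{|I|}\exp\Big(-\sum_{D\text{ touches }I,\ 6\le|D|\le\sqrt N}\Psi(D)\Big)\tag{2.1}$$
*on connected interfaces of the cylinder $\mathbb Z^3/\langle\mathbf v_1,\mathbf v_2\rangle$. Under (2.1), $\mathbb P(|I|\ge k)\le e^{-k}$ for $k>2|\mathbb T_N|$.*

*Proof.* The interface $I_0$ that follows the plane spanned by the periods has at most $1.1|\mathbb T_N|$ plaquettes. Let $\mathcal G$ be the union of the non-bounding contours. Taking the symmetric difference with $\mathcal G$ and $I_0$ shows that each value of $\mathcal G$ has probability at most $\tau^{|\mathcal G|-|I_0|}$. Its components have size at least $N/C'$, so there are at most $C^k$ values of size $k$. Hence $|\mathcal G|\le2|\mathbb T_N|$ except with probability $e^{-|\mathbb T_N|}$.

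On this event each component of $\mathcal G$ lifts to the cylinder and separates its ends, so it has at least $|\mathbb T_N|$ plaquettes. The number of components is odd, hence equal to one. The cluster expansion for the remaining contours [5, Ch. 5] gives (2.1), once the clusters of size greater than $\sqrt N$ are dropped. The tail bound follows from the same comparison with $I_0$. ∎

Height differences are at most $C'|I|$, so it suffices to prove both results for (2.1).

### 2.2. Tiles

Let $\mathbb H$ be the hexagonal lattice dual to $\mathbb T$. Its vertices are the black and white triangles. The plaquette dual to $(\mathbf x,\mathbf x+e_i)$ projects onto two adjacent triangles, that is, onto an edge of $\mathbb H$, said to be of *type* $i$. The plaquette is *forward* if $\sigma_{\mathbf x}=+$, and *backward* otherwise. Let $\mathsf m(e)$ be the number of forward plaquettes above $e$ minus the number of backward ones.

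The bonds above the sides of a triangle $t$ form a helix running from the plus phase to the minus phase. Therefore
$$\sum_{e\ni t}\mathsf m(e)=1,\qquad |I|=|\mathbb T_N|+2\,\#\{\text{backward plaquettes}\}.\tag{2.2}$$
Also $h(x+\bar e_i)-h(x)=\frac13-\mathsf m(e)$, where $e$ is the edge crossed.

A *flow* is an integer function on edges satisfying the first identity in (2.2). Its *flux* $\mathsf F=(\mathsf F_1,\mathsf F_2)$ consists of its sums over the edges of types 1 and 2. Given $\mathbb T_N$, prescribing the flux is the same as prescribing the periods.

Expand the exponential in (2.1) as a sum, over sets of *decorations* $D$ touching $I$, of $\prod_D(e^{-\Psi(D)}-1)$. Call a column *bad* if it changes sign more than once. Link two triangles in either of the following cases:

- a plaquette of $I$ covers both;
- both are within distance 3 of one bad column, or of the projection of one decoration.

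A *tile* is a linked component, together with the spins in the columns at its corners and its decorations, modulo translation by $\mathbf d$. This is a local notion, which makes sense in the plane too. The *size* of a tile is its number of backward plaquettes plus $\sum|D|$.

For a type-2 edge $(\mathsf b,\mathsf w)$, let $\mathsf w_i$ and $\mathsf b_i$ ($i=1,3$) be the type-$i$ neighbors of $\mathsf b$ and $\mathsf w$. The *kink* at this edge is the tile on these six triangles with $\mathsf m(\mathsf b,\mathsf w)=-1$ and $\mathsf m=1$ on the four adjacent edges.

**Lemma 2.2.**

(a) *Decorated interfaces, of all fluxes, are in bijection with partitions of the torus into tiles.*

(b) *A tile of size $k\ge1$ has at most $Ck$ triangles and plaquettes. At most $C^k$ such tiles contain a given triangle.*

(c) *Tiles of size 0 are dimers. A tile of size 1 with a backward plaquette of type 2 and no forward one of that type is a kink.*

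*Proof.* (a) The flows of the tiles add up to a flow. This determines $h$ up to a constant, and hence the position of each tile. A good column is determined by its height and a bad one is interior to a single tile, so the spins are consistently defined.

Connectedness of $I$ is a condition on each tile separately. Indeed, a column through the region bounded by an extra component is bad, so that component and all plaquettes touching it lie in one tile. If there are several non-bounding components, all columns are bad and there is only one tile.

(b) The six triangles around a bad column are all covered by backward plaquettes. So every triangle of the tile is within bounded distance of a backward plaquette or a decoration, and (2.2) then bounds the number of plaquettes.

The triangles and the flow can be chosen in $C^k$ ways. They determine the plaquettes lying between two good columns. Since $I$ is connected, all other plaquettes and decorations are joined to these within the tile, or else the tile is itself connected. The lattice animal bound leaves $C^k$ choices.

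(c) The first claim is clear. In the second, only $\mathsf b$ and $\mathsf w$ are covered by a backward plaquette, so no column is bad. An adjacent edge with $\mathsf m=2$ would force a second backward plaquette, so all four have $\mathsf m=1$. ∎

### 2.3. Signs

Attach Grassmann variables $\bar\psi_{\mathsf b}$ and $\psi_{\mathsf w}$ to the black and white triangles.

**Lemma 2.3.** *Each tile $P$ can be assigned a signed product $\psi_P$ of the variables of its triangles, depending only on its flow, so that for every partition into tiles, $\int\prod_P\psi_P$ is a sign depending only on the flux. A dimer gets $\bar\psi_{\mathsf b}\psi_{\mathsf w}$, and a kink gets*
$$-(\bar\psi_{\mathsf b_3}\psi_{\mathsf w_1})(\bar\psi_{\mathsf b}\psi_{\mathsf w_3})(\bar\psi_{\mathsf b_1}\psi_{\mathsf w}).$$

*Proof.* Take anticommuting generators $\mathsf e_t$ with $\mathsf e_t^2=1$. For an integer function $\mathsf m$ on edges, let $\mathsf P(\mathsf m)=\prod(\mathsf e_{\mathsf b}\mathsf e_{\mathsf w})^{\mathsf m(\mathsf b,\mathsf w)}$, with the edges ordered by type, and let $\mathsf s(\mathsf m)=\prod_e(-1)^{\binom{\mathsf m(e)}2}$. For the flow of a tile, $\mathsf s\mathsf P$ is a signed product of its generators, and this defines $\psi_P$. The map $\mathsf s\mathsf P$ is multiplicative over vertex-disjoint supports.

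Flows with the same flux differ by a sum of functions $\mathsf o$ that alternate between $\pm1$ around one hexagon. So it suffices to show that $\mathsf s\mathsf P(\mathsf m+\mathsf o)=\mathsf s\mathsf P(\mathsf m)$.

Writing $\mathsf m_i(t)$ for the value on the type-$i$ edge at $t$, reordering $\mathsf P(\mathsf m)\mathsf P(\mathsf o)$ into $\mathsf P(\mathsf m+\mathsf o)$ costs the parity of $\sum_t\sum_{i>i'}\mathsf m_i(t)\mathsf o_{i'}(t)$. By (2.2), the corners of the hexagon between types $(1,2)$, $(2,3)$ and $(3,1)$ contribute $\mathsf m_2$, $\mathsf m_3$ and $\mathsf m_1+1$ modulo 2. The total is the sum of $\mathsf m$ around the hexagon. The factor $\mathsf s$ changes by the parity of the same sum plus 3.

Thus $\mathsf s\mathsf P$ changes by a sign independent of $\mathsf m$. This sign is $+$, since rotating three dimers is an even permutation.

Finally, apply this to a kink together with the opposite dimer of the hexagon through $\mathsf w_1,\mathsf b,\mathsf w,\mathsf b_3$. Adding $\mathsf o$ produces four dimers, and one transposition gives the stated monomial. ∎

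### 2.4. Kinks as dominoes

Label a black triangle and its type-3 neighbor by the same $x\in\mathbb Z^2$, so that its type-$i$ neighbor is at $x+e_i$ for $i=1,2$. A *source* $A=(A_1(x),A_2(x))$ is a function on the edges of types 1 and 2. For $a',c'>0$ and a *twist* $\theta\in\mathbb R^2$, define
$$Z(\theta,A)=\sum\pm(a'e^{i\theta_1})^{\mathsf F_1}(c'e^{i\theta_2})^{\mathsf F_2}\,\tau^{2\#\{\text{backward}\}}\prod_D(e^{-\Psi(D)}-1)\;e^{\langle A,\mathsf m\rangle}.$$
The sum is over decorated interfaces of all fluxes, and the sign is that of Lemma 2.3 times $(-1)^{\mathsf F_1+\mathsf F_2}$. Let $Z_\star(A)$ be the Fourier coefficient of $Z(\cdot,A)$ at the flux of our periods. Then
$$\mathbb E\,e^{\langle A,\mathsf m\rangle}=Z_\star(A)/Z_\star(0).\tag{2.3}$$

**Proposition 2.4.** *Let $\frac14\le a'\le2$ and $\tau/4\le c'\le2$. Then*
$$Z(\theta,A)=\int\exp\big(\bar\psi K'\psi+U(\psi,A)\big),$$
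*where the fields satisfy $\psi(x+\bar{\mathbf v}_i)=e^{i\theta\cdot\bar{\mathbf v}_i}\psi(x)$, with the opposite phase for $\bar\psi$, and $K'$ has symbol*
$$1-a'e^{ik_1}-c'e^{ik_2}-\tau^2\frac{a'}{c'}e^{i(k_1-k_2)}.\tag{2.4}$$
*Here $U$ consists of the $A$-dependent part of the quadratic form and a sum of polymers with the following properties.*

- *A polymer of size $k\ge1$ is a monomial of degree and diameter at most $Ck$.*
- *Its coefficient is at most $C^k\tau^{\max(k,2)}$ times $e^{\langle A,\mathsf m\rangle}$, where $\sum|\mathsf m|\le Ck$.*
- *At most $C^k$ polymers of size $k$ contain a given triangle.*

*Apart from sizes exceeding $\sqrt N/C$, the action is the periodization of a real, translation-invariant action on $\mathbb Z^2$. Adding the lattice gradient of a function $\alpha$ to $A$ has the same effect as replacing $(\bar\psi,\psi)$ by $(e^{-\alpha}\bar\psi,e^\alpha\psi)$.*

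*Proof.* A backward plaquette has weight at most $C\tau^2$ if it is of type 1 or 3, and weight $\tau^2/c'\le4\tau$ if it is of type 2. In the latter case, a forward plaquette of type 2 restores the factor $c'$. By Lemma 2.2, all tiles other than dimers and kinks obey the stated bounds.

Split each kink as in Lemma 2.3 into a *long edge* $(\mathsf b_3,\mathsf w_1)$, of weight $-\tau^2a'/c'$, and two dimers covering its *guards* $\mathsf b,\mathsf w$. No dimer can serve two long edges in this way. We thus get all partitions into dimers, long edges and other tiles in which every long edge is *regular*, meaning that its guards are covered by those two dimers.

Write $\mathbf 1_{\text{regular}}=1-\mathbf 1_{\text{irregular}}$ and expand. Merge each long edge marked irregular with the pieces covering its guards. Since $\mathsf b_3$ and $\mathsf w_1$ are taken, these pieces include another long edge, a tile of positive size, or the type-2 dimer $(\mathsf b,\mathsf w)$. Giving long edges size 1, the merged polymers again obey the bounds.

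The only remaining constraint is that the pieces partition the triangles, and the Grassmann integral enforces it. Dimers and unmerged long edges give (2.4). The last assertion follows from (2.2). ∎

The long edges are diagonals of the hexagons, one in each. So (2.4) is the Kasteleyn symbol of a domino model on the square lattice with positive weights.

## 3. The reference model and its scales

Put $\varphi=\pi n_1$ and $\gamma=\pi n_2$, so that $0\le\gamma\le\varphi$ and $2\varphi+\gamma\le\pi$. Let $K$ be the symbol (2.4) with parameters $(a,c)$, chosen so that it vanishes at $p=(\gamma,-\varphi)$. With $Y=ce^{ik_2}$,
$$K(k)=ae^{ik_1}\Big(1+\frac{\tau^2}Y\Big)\big(e^{R(k_2)-ik_1}-1\big),\qquad R=\log\frac{1-Y}{a(1+\tau^2/Y)}.\tag{3.1}$$
The requirement is that $R(-\varphi)=i\gamma$.

**Lemma 3.1.** *Such $(a,c)$ exist, and they satisfy*
$$\tau/2\le c\le1.3,\qquad\tfrac13\le a\le1.5,\qquad|1-a|+\gamma/\varphi\le Cc,$$
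*with $c\le0.6$ if $\varphi$ is small. The only zeros of $K$ are $\pm p$, and $|K|\ge c|\cos k_2-\cos\varphi|/C$. The gradient of $(2\pi)^{-2}\int\log|K|$ with respect to $(\log a,\log c)$ is $(n_1,n_2)$.*

*Proof.* The quantity
$$\operatorname{Im}R(-\varphi)=\arg(1-ce^{-i\varphi})-\arg(1+\tau^2c^{-1}e^{i\varphi})$$
increases with $c$, is negative at $c=\tau/2$, and tends to $\pi-\varphi>\gamma$. This fixes $c$, and then $\operatorname{Re}R(-\varphi)=0$ fixes $a$.

The triangle with vertices $0,1,1-ce^{-i\varphi}$ has angles $\varphi$ and $\gamma'=\gamma+O(\tau\sin\varphi)$, with $\gamma'\ge\gamma$. So
$$c=\frac{\sin\gamma'}{\sin(\varphi+\gamma')},\qquad|1-ce^{-i\varphi}|=\frac{\sin\varphi}{\sin(\varphi+\gamma')}.$$
Since $\varphi+\gamma\le2\pi/3$, the bounds follow.

Next, $e^{2\operatorname{Re}R}$ is a function of $\cos k_2$ with derivative at most $-c/C$. This locates the zeros and gives the lower bound. By Jensen's formula, the integral equals $\log a+\frac1{2\pi}\int_\varphi^{2\pi-\varphi}\operatorname{Re}R$. Its two derivatives are $\varphi/\pi$ and $\frac1{2\pi}[\operatorname{Im}R]_\varphi^{2\pi-\varphi}=\gamma/\pi$. ∎

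We fix constants in the following order: $L$ large; $\kappa$ small and $\mathfrak h$ large; $\delta$ small; and finally $\beta_0$. From now on $C_0$ denotes constants independent of all of these, $C$ may depend on $L,\kappa,\mathfrak h$, and $C_\delta$ may depend on $\delta$ as well.

A *scale* consists of an energy $E$ and a linear coordinate $\xi$ on momenta. It defines the norm $|k|=|\xi|$, a dual norm $|x|$ on positions, and the number $\Omega$ of lattice sites per unit area. Let $\tilde k_1=k_1+k_2\gamma/\varphi$. We use the following sequence of scales.

1. The *bare* scale, with $\xi=(k_1/c,k_2)$ and $E=c$.
2. The *parabolic* scales, one for each $i\ge0$ with $\kappa_i:=\kappa L^{-i}\ge10\varphi$ (there may be none). Here $\xi=(\tilde k_1/(c\kappa_i^2),k_2/\kappa_i)$ and $E=c\kappa_i^2$.
3. The *conical* scales $j\ge0$. Here $E=E_j=\delta c\varphi^2L^{-j}$, and $\xi\in\mathbb R^2=\mathbb C$ is defined by $k\cdot\nabla K(p)=E_j\xi$.

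We write $|\cdot|_j$ and $\Omega_j$ at the conical scale $j$. The map $T$ of Theorem 1 is the position coordinate dual to $\xi$ at $j=0$.

Fix a smooth radial cutoff, equal to 1 on the *plateau* $|\xi|\le1$ and to 0 for $|\xi|\ge2$. Let $\chi$ be this cutoff centered at 0 at parabolic scales, and the sum of its translates to $\pm p$ at conical scales. At the bare scale let $\chi=1$. For $\mathcal C=(\chi-\chi_{\rm next})/K$, define
$$\mathfrak g^2=\Omega E\int|\mathcal C(k)|\,dk,\qquad\mathfrak a=E\sum_x|\mathcal C(x)|(1+|x|)^{20}.$$

**Lemma 3.2.** *On $|\xi|\le10$, with errors measured in $C^{30}$, we have at parabolic scales*
$$K/E=\mu_1\big(-i\xi_1+\mu_2(\xi_2^2-\varphi^2/\kappa_i^2)\big)+O(\kappa),\qquad\mu_1,\mu_2\in[C_0^{-1},C_0],\tag{3.2}$$
*and at conical scales*
$$K(p+k)/E=\xi+O(\delta L^{-j}),\qquad K(-p+k)/E=-\bar\xi+O(\delta L^{-j}).\tag{3.3}$$
*The momentum norm at least doubles from each scale to the next. At the bare scale, $\mathfrak g^2\le C_\delta\beta$ and $\mathfrak a\le C_\delta$. At all other scales, $\mathfrak g$ is bounded in terms of $L$, and so is $\mathfrak a$, except that $\mathfrak a\le C_\delta$ at the last parabolic scale.*

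*Proof.* Where $|1-Y|$ is bounded below, all derivatives of $R$ are $O(c)$. The function $\tilde R=R+ik_2\gamma/\varphi$ vanishes at $\pm\varphi$, and $R-ik_1=\tilde R-i\tilde k_1$. For small $\varphi$, $R''(0)$ is positive and of order $c$, so
$$\tilde R=\tfrac12R''(0)(k_2^2-\varphi^2)+O(c\kappa_i^3).$$
With (3.1), this gives (3.2).

For all $\varphi$, we have $\tilde R'(-\varphi)=O(c\varphi)$ and $-\operatorname{Re}\tilde R'(-\varphi)\ge c\varphi/C$. So in the variables $(\tilde k_1/(c\varphi^2),k_2/\varphi)$, the function $K/(c\varphi^2)$ has bounded derivatives near $p$ and a uniformly invertible differential at $p$. This gives (3.3), using $K(-k)=\overline{K(k)}$. It also gives the comparison of norms, using $\gamma/\varphi\le Cc$. The bounds at non-bare scales follow by integration by parts, since $1/|K|$ is integrable at a simple zero.

At the bare scale, $K=1-e^{ik_1}+O(c)$. Together with Lemma 3.1 and (3.1), this gives $|K|\ge(|k_1|+c)/C_\delta$ on the support of $\mathcal C$. Hence
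$$|\partial_1^r\partial_2^l\mathcal C|\le C_\delta(|k_1|+c)^{-1-r}.$$
The dyadic piece with $|k_1|+c\asymp t$ contributes at most $C_\delta$ to $\mathfrak g^2$ and $C_\delta c/t$ to $\mathfrak a$. There are $O(\beta)$ pieces. ∎

## 4. One renormalization step

The tools of this section are standard; see [7, 17] for similar formulations.

### 4.1. Norms

Let $\langle\cdot\rangle_g$ be the Gaussian Grassmann expectation with $\langle\bar\psi(y)\psi(x)\rangle_g=g(x,y)$, and let $K_\theta$ be $K$ acting on twisted fields. For almost every $\theta$,
$$Z(\theta,A)=\det K_\theta\,\langle e^V\rangle_{1/K},\qquad V=\bar\psi(K'-K)\psi+U.\tag{4.1}$$
At each scale we will have a potential $V$, to be integrated with covariance $g=\chi/K$.

At conical scales we write $\psi(x)=\sum_{\omega=\pm}e^{i\omega p\cdot x}\psi_\omega(x)$, with conjugate phases for $\bar\psi$, and symbols acting on $\psi_\omega$ are centered at $\omega p$. Put $\rho_\omega=\bar\psi_\omega\psi_\omega$. A monomial is *neutral* if it has as many $\bar\psi_\omega$ as $\psi_\omega$ for each $\omega$, and *charged* otherwise.

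A term of degree $(r,l)$ has $r$ factors $\bar\psi$, $r$ factors $\psi$ and $l$ factors $A$. Translations change each of our kernels at most by a phase. Summing also over indices, set
$$\|V\|=\sum_{r,l}\mathfrak h^{2r+l}(\Omega E)^{-r}\varkappa^l\;\Omega\sum_{x_1=0,\,x_2,\dots}|V_{r,l}(x_1,x_2,\dots)|\,(1+\operatorname{diam}\{x_i\})^s.$$
The source weight $\varkappa$ is divided by $L$ at each step. At the bare scale, $\mathfrak h$ is replaced by a large multiple $C_\delta\sqrt\beta$. Terms without fields do not affect the other terms. We keep the constant term out of the norm, and in potentials also the term of degree $(0,1)$, which vanishes on sources of mean zero.

At non-bare scales, we identify kernels that agree on fields and sources with Fourier support in $|\xi|\le4$, and take the infimum of the norm over representatives. On the torus, the infimum is over planar kernels with the given periodization. Planar potentials are measured with $s=10$, and everything else with $s=6$.

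All estimates on a step will hold with the input measured using radius 2 and weight $\mathfrak h/2$, and the output using radius 4 and weight $\mathfrak h$. This leaves room for operations that cost a power of the degree or a little of the radius, which we will not track.

### 4.2. Integration and change of scale

Let $\mu_{\mathcal C}F(\psi)=\langle F(\psi+\cdot)\rangle_{\mathcal C}$ and $\mathcal R(V)=\log\mu_{\mathcal C}e^V$.

**Lemma 4.1.** *Suppose $\mathfrak h\ge C_0\mathfrak g$. Then $\mathcal R$ is analytic for $\|V\|\le\mathfrak h^2/(C_0\mathfrak a)$. With the weight $\mathfrak h$ halved on the left,*
$$\|\mu_{\mathcal C}V-V\|\le C_0(\mathfrak g/\mathfrak h)^2\|V\|,\qquad\|\mathcal R(V)-\mu_{\mathcal C}V\|\le C_0\mathfrak a\mathfrak h^{-2}\|V\|^2.$$
*The same holds on a twisted torus whose shortest period has length $\ell\ge1$. There, integration commutes with periodization up to an error of norm at most $C(\mathfrak a,\mathfrak g)\ell^{-4}\|V\|$. The constants generated per unit area obey the same bounds.*

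*Proof.* We use the Battle–Brydges–Federbush formula [8, Lemma 3]. It expresses the $n$-th cumulant of monomials as a sum over spanning trees. Each tree contributes the product of the covariances along its lines, times an average of Gram determinants in the other contracted fields. By the Gram–Hadamard inequality, a determinant costs at most $\mathfrak g$ per field in our units.

Summing the positions along the tree gives $\mathfrak a^{n-1}$, since the diameter weight is submultiplicative. At a vertex with $2r$ fields, $d$ of which are on the tree, the choices cost
$$\frac{(2r)!}{(2r-d)!}\Big(\frac{\mathfrak h}2+\mathfrak g\Big)^{2r-d}\le d!\,(\mathfrak h/4)^{-d}\,\mathfrak h^{2r}.$$
By Cayley's formula, $\sum_{\text{trees}}\prod_id_i!\le C_0^n\,n!$. So the $n$-th order term is at most $(C_0\mathfrak a\mathfrak h^{-2})^{n-1}\|V\|^n$. The bound on $\mu_{\mathcal C}V-V$ is the case $n=1$ with at least one contraction.

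On the torus, lift the tree lines to the plane. The only change is that the determinants involve the periodized covariance. It has a comparable Gram constant and differs from $\mathcal C(x)$ by at most $C(\mathfrak a,\mathfrak g)\ell^{-4}(1+|x|)^4$. Interpolating linearly between the two covariances gives the error bound, at the cost of lowering $s$ from 10 to 6. ∎

**Lemma 4.2.** *Measuring a term of degree $(r,l)$ at the next scale multiplies its norm by at most $C_0^{r+l}L^{2-r-l}$ between conical scales, and by at most $C_0^{r+l}L^{3-r-l}$ between parabolic ones. For $r+l\le3$ there are additional gains:*

(a) *a factor $C_0L^{-e}$ if the Fourier transform of the kernel vanishes to order $e\le3$ at zero, with $\xi_1$ counted twice at parabolic scales;*

(b) *a factor $C_0/L$ if two of the $\psi$'s have the same index, and another if two of the $\bar\psi$'s do.*

*Proof.* The first assertion is the change of units. For (a), write each field and source as its convolution with a smooth kernel that reproduces the momenta allowed at the next scale. Taylor expand these kernels about the position of one leg. The terms of order less than $e$ cancel by assumption.

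Let $\Delta$ be the diameter at the next scale, which is at most $1/L$ times the current one. If $\Delta\le1$, the Taylor remainder gains $L^{-e}$. If $\Delta>1$, each term is bounded by $C_0\Delta^s$, and the diameter weight gains $L^{-s}$.

For (b), use $\psi(x)\psi(y)=\psi(x)(\psi(y)-\psi(x))$ and argue in the same way. ∎

### 4.3. The step

Before the conical scales, a step is simply $V\mapsto\mathcal R(V)$. At a conical scale, decompose
$$V|_{A=0}=\bar\psi(-iB\cdot\nabla K)\psi+\sum_\omega\bar\psi_\omega(z_\omega K+Ey_\omega\xi^*_\omega)\psi_\omega+\lambda\,\Omega E^2\sum_x\rho_+\rho_-+W,\tag{4.2}$$
where $\xi_+^*=\bar\xi$ and $\xi^*_-=-\xi$. The coefficients are chosen so that the bilinear symbols of $W$ vanish to second order at zero, and its $\rho_+\rho_-$ kernel has zero sum. By (3.3) this is possible, and $B\in\mathbb R^2$ because the kernels are real in the original fields.

Charged terms of degrees $(1,0)$ and $(1,1)$ vanish, since they carry the large momentum $2p$. Every quartic term other than $\rho_+\rho_-$ falls under Lemma 4.2(b). Thus the change of scale contracts $W$ by a factor $\frac14$, once $L$ is large.

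A conical step consists of three moves.

1. Subtract $V_z=\sum_\omega\bar\psi_\omega z_\omega K\psi_\omega$ from $V$, and replace $g$ by $g'=\chi/(K(1+z\chi))$. On the torus this produces the factor $\prod_k(1+z\chi(k))$.
2. Integrate the covariance $g'-\chi_{\rm next}/((1+z)K)$. It obeys the bounds of Lemma 3.2.
3. Replace $\psi_\omega$ by $\psi_\omega/(1+z_\omega)$, so that the remaining covariance is $\chi_{\rm next}/K$.

Let $\eta>0$ be a small absolute constant. Choose $\mathfrak h$ so large that $\mu_{\mathcal C}-1$, followed by the change of scale, has norm much smaller than $\eta$. To first order, the step removes $z$ and preserves $B,y,\lambda$. The self-contraction of the $\lambda$-term is $O(\delta\lambda)$, since the leading part of (3.3) is odd. Marking the output with primes, we obtain
$$\begin{aligned}|B'-B|_j+|z'|+|y'-y|+|\lambda'-\lambda|&\le\eta\|W\|+C(\delta|\lambda|+\|V\|^2),\\ \|W'\|&\le\tfrac12\|W\|+C(\delta|\lambda|+\|V\|^2).\end{aligned}\tag{4.3}$$
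The step preserves neutrality, and all charged terms contract, including those with sources. So, as long as $V$ is small,
$$\|(V')^{\rm ch}\|\le\tfrac12\|V^{\rm ch}\|.\tag{4.4}$$

### 4.4. Insertions

An *insertion of momentum $q$* is a series $O$ whose kernels acquire an extra phase $e^{iq\cdot x}$ under translation by $x$. Let $\mathcal LO$ be the derivative of the step in the direction $O$, with $z$ held fixed. At the conical scale $j$, put $\|O\|'=L^{-j}\|O\|$, where the term of degree $(0,1)$ is now included. By Lemmas 4.1 and 4.2, in the plane or on the torus,
$$\|\mathcal LO\|'\le C_0\|O\|'.\tag{4.5}$$

From now on, momenta and sources are expressed in the coordinate $\xi$ of the conical scale 0. For $q=0$, write
$$O=E_0\sum_{\omega,x}\varrho_\omega\rho_\omega(x)+\Omega_0^{-1}\sum_x\Gamma\cdot A(x)+O^\perp,$$
where the kernels of degrees $(1,0)$ and $(0,1)$ of $O^\perp$ have zero sum. Let $O^\flat$ be $O$ without its $\Gamma$-term. The same lemmas give
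$$\begin{aligned}\mathfrak h^2|\varrho(\mathcal LO)-\varrho(O)|&\le\eta\|O^\flat\|',\\ \|(\mathcal LO)^\perp\|'&\le\tfrac14\|O^\perp\|'+\eta\|O^\flat\|',\\ |\Gamma(\mathcal LO)-\Gamma(O)|&\le C'\|O^\flat\|'.\end{aligned}\tag{4.6}$$

## 5. Ward identities

Let $\partial=-\delta/\delta\bar\psi$ and $\bar\partial=\delta/\delta\psi$ be left derivatives. Then $\mu_{\mathcal C}\psi=(\psi+\mathcal C\partial)\mu_{\mathcal C}$ and $\mu_{\mathcal C}\bar\psi=(\bar\psi+\bar\partial\mathcal C)\mu_{\mathcal C}$. With $G=(1-\chi)/K$, define
$$\Pi=K\psi-\chi\partial,\qquad\bar\Pi=\bar\psi K-\bar\partial\chi,\qquad\Phi=\psi+G\partial,\qquad\bar\Phi=\bar\psi+\bar\partial G.$$
Integration by parts gives $\langle\Pi F\rangle_g=\langle\bar\Pi F\rangle_g=0$ for all $F$.

Let $X$ be multiplication by a function of $x$, which may depend on $\omega$. Put $\mathcal D=\bar\Pi X\Phi-\bar\Phi X\Pi$. Using $KG+\chi=1$, we find that, up to a trace term which is a constant,
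$$\mathcal D=\delta_X+\bar\psi[K,X]\psi+\bar\psi[K,X]G\partial+\bar\partial G[K,X]\psi+\bar\partial(GX\chi-\chi XG)\partial.\tag{5.1}$$
Here $\delta_X$ is the derivation $\psi\mapsto X\psi$, $\bar\psi\mapsto-\bar\psi X$. Define the insertion $\mathcal I(V;X)=e^{-V}\mathcal De^V$, which is a polynomial of degree two in $V$.

**Lemma 5.1.** *Let $X$ be $e^{iq\cdot x}$ times a constant depending on $\omega$, with $|q|\le\frac12$ at the current scale.*

(a) *On the torus, $\langle\mathcal I(V;X)e^V\rangle_g=0$ for every nonzero $q$ in the dual lattice.*

(b) *If also $|q|\le\frac12$ at the next scale, then $\mathcal L\,\mathcal I(V;X)=\mathcal I(V_{\rm next};X)$ up to a constant.*

*Proof.* (a) Move $\Pi$ to the left in $\mathcal D$. This costs a trace, which vanishes for $q\ne0$.

(b) The operator $\mathcal D$ is defined for any pair $(K,g)$, with $\chi=Kg$. Conjugation by $\mu_{\mathcal C}$ turns $\Pi$ and $\Phi$ for $(K,g)$ into those for $(K,g-\mathcal C)$. So move 2 preserves the form of $\mathcal D$ exactly. So does move 3, which takes $(1+z)K$ back to $K$.

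In move 1, conjugation by $e^{V_z}$ replaces $\partial$ by $\partial-zK\psi$. Write $\Pi',\Phi'$ for the operators of the pair $((1+z)K,g')$. Then $\Pi$ becomes $\frac{1+z\chi}{1+z}\Pi'$, and $\Phi$ becomes an operator that agrees with $\Phi'$ on the plateau.

The discrepancy in $\mathcal D$ is therefore a sum of terms, each having on its left a mode of $\Pi'$ or $\bar\Pi'$ with $|\xi|\ge\frac12$. After move 2 the covariance vanishes on such a mode, so the factor becomes a multiple of the field with that momentum. It is zero on the fields allowed at the next scale.

At each order in $V$ these are identities between finitely many connected diagrams, so they hold in the plane as well. ∎

Differentiating at $q=0$ extends (b) to linear functions $X$, provided that $V$ is neutral or $X$ does not depend on $\omega$. In these cases $X$ enters only through differences, so the insertion is translation invariant.

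For $\mathbf u=(u,u')\in\mathbb C^2\times\mathbb C^2$, let $X_{\mathbf u}$ be $u\cdot x$ on $\psi_+$ and $u'\cdot x$ on $\psi_-$. Define the *currents*
$$J_j(\mathbf u)=\mathcal I(V_j^0;X_{\mathbf u}),$$
where $V_j^0$ is the neutral part of the potential $V_j$ at the conical scale $j$. Lemma 5.1(b), applied to $V^0_j$, gives
$$\|\mathcal LJ_j(\mathbf u)-J_{j+1}(\mathbf u)\|'\le C\|V_j^{\rm ch}\|\,|\mathbf u|.\tag{5.2}$$

Let $\partial_AV[f]$ denote the derivative in the direction of the source $f$. For constant $f$, the last assertion of Proposition 2.4 says that $\partial_AV[f]=\mathcal I(V;f\cdot x)$ at the bare scale. Both sides evolve by $\mathcal L$. Hence, up to constants,
$$\partial_AV_j[f]=\mathcal I(V_j;f\cdot x),\qquad\partial_AV_j^0[f]=J_j(f,f).\tag{5.3}$$

We now compute the leading parts of the currents. For $u\in\mathbb C^2$, write $u^\pm=u_1\pm iu_2$. Set
$$\varepsilon=\tau^{1/8},\qquad\varepsilon_1=\delta^{1/2}\varepsilon.$$

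**Lemma 5.2.** *Suppose that $|B|_j,|z|,\|W\|\le\varepsilon_1$ and $|y|,|\lambda|\le3\varepsilon$ at the scale $j$. Then $J_j(\mathbf u)$ has*
$$\begin{aligned}\varrho_+&=-i\Big(u^++y_+u^-+\frac\lambda{4\pi}u'^+\Big)+O(\varepsilon_1|\mathbf u|),\\ \varrho_-&=\phantom{-}i\Big(u'^-+y_-u'^++\frac\lambda{4\pi}u^-\Big)+O(\varepsilon_1|\mathbf u|),\end{aligned}\tag{5.4}$$
*and*
$$\Gamma\cdot f=\frac{u^-f^++u'^+f^-}{4\pi}+O\big((\varepsilon+L^{-j})|\mathbf u||f|\big).\tag{5.5}$$

*Proof.* For a symbol $F$, the commutator $[F,u\cdot x]$ has symbol $\dot F=-iu\cdot\nabla F$. The last operator in (5.1) thus has symbol
$$\Theta=-\dot\chi/K-\chi(1-\chi)\dot K/K^2.$$
Both $G$ and $\Theta$ vanish on the plateau. So only two things contribute to $\varrho$: the commutator of $X$ with $K$ plus the bilinear part of $V$, and the contraction of two legs of $V$ by $\bar\partial\Theta\partial$. By (3.3) and (4.2), the first gives the terms without $\lambda$ in (5.4).

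The contraction sends $\rho_\omega(x)$ to $-\int\Theta_\omega\,dk/(2\pi)^2$. For $K=\xi$, the second term of $\Theta$ integrates to zero by symmetry, while $\int u\cdot\nabla\chi/\xi=-\pi u^-$ in polar coordinates. The case $K=-\bar\xi$ is similar. Therefore
$$\Omega_0E_0\int\frac{\Theta_+\,dk}{(2\pi)^2}=-\frac{iu^-}{4\pi},\qquad\Omega_0E_0\int\frac{\Theta_-\,dk}{(2\pi)^2}=\frac{iu'^+}{4\pi},$$
up to $O(\delta L^{-j}|\mathbf u|)$. This gives the $\lambda$-terms. The contributions of $B,z,W$ are $O(\varepsilon_1)$.

Finally, $\Gamma\cdot f$ is the same contraction applied to the bilinear part of $\partial_AV^0_j[f]$ at $A=0$. By (5.3), this is $\bar\psi[K,f\cdot x]\psi+O(\varepsilon|f|)$, whose symbols at the two zeros are $-iE_0f^+$ and $iE_0f^-$. This gives (5.5). ∎

## 6. Controlling the flow

### 6.1. The invariant plane

Let $\mathcal P_j\subset\mathbb C^4$ be the set of $\mathbf u$ with $\varrho(J_j(\mathbf u))=0$. By (5.4), it is a plane, and it is a graph over the coordinates $(u^-,u'^+)$.

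**Lemma 6.1.** *Suppose that $V_0,\dots,V_j$ are related by the step and satisfy the hypothesis of Lemma 5.2, and that $\|V_0\|\le C\varepsilon_1$. Suppose also that either $A=0$ or their $A$-dependent parts have norm at most $\varepsilon_1$. Then for $\mathbf u\in\mathcal P_j$ and $i\le j$,*
$$|\varrho(J_i(\mathbf u))|\le C\varepsilon_1(3/4)^i|\mathbf u|,\qquad\|J_i(\mathbf u)^\flat\|'\le C(3/4)^i|\mathbf u|.$$

*Proof.* Take $|\mathbf u|=1$. Let $F_i=(\bar\psi[K,X_{\mathbf u}]\psi)^\perp$, so that $\|F_i\|'\le C\delta L^{-i}$ by (3.3). These insertions solve the linearized flow at $V=0$, up to constants. By (5.2) and (4.4), the differences $O_i=J_i(\mathbf u)-F_i$ satisfy
$$\|O_{i+1}-\mathcal LO_i\|'\le C\varepsilon_12^{-i},\qquad\|O_0^\perp\|'\le C\varepsilon_1,\qquad\varrho(O_j)=0.$$
Let $S=\max_{i\le j}(4/3)^i\|O_i^\flat\|'$. Sum the first inequality of (4.6) backward from $j$, and iterate the second forward from 0. This gives
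$$\mathfrak h^2|\varrho(O_i)|+\|O_i^\perp\|'\le(6\eta S+C\varepsilon_1)(3/4)^i.$$
Hence $S\le C_0\eta S+C\varepsilon_1$, and so $S\le C\varepsilon_1$. ∎

### 6.2. Tuning the weights

**Proposition 6.2.** *There exist $a',c'$ as in Proposition 2.4 such that, in the plane and at $A=0$, the step can be iterated forever. At every conical scale, $|B|_j,|z|,\|W\|\le\varepsilon_1$ and $|y|,|\lambda|\le\varepsilon$.*

*Proof.* We first solve a truncated system. Take any sequence $(B_\sigma)$ in $\mathbb R^2$, indexed by all the scales $\sigma$, with $|B_\sigma|_\sigma\le\varepsilon_1$. Start from (4.1) with $(a',c')=(ae^{B_1},ce^{B_2})$, where $(B_1,B_2)$ is the bare entry.

After the step from $\sigma$, write the $B$-coordinate of the output as $B_\sigma+\Delta_\sigma$, and replace it by the next entry of the sequence. At conical scales, also retract $(y,\lambda)$ radially onto the ball of radius $\varepsilon$. At a parabolic scale, the $B$-coordinate is defined by matching the value and the $\xi_2$-derivative at zero of the bilinear symbol with those of $-iB\cdot\nabla K$. By (3.2), this defines a uniformly bounded projection.

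We claim that $|\Delta_\sigma|_\sigma\le\varepsilon_1/2$ at every scale.

*Bare scale.* We have $K'-K=-iB\cdot\nabla K$ up to second order in $B$. Since $\Omega=1/c\le2/\tau$, Proposition 2.4 bounds the norm of the polymers by $C_\delta\beta^C\tau$. By Lemma 4.1, the output differs from the $B$-term by at most $C_\delta\beta^C(\tau+\varepsilon^2)\le\varepsilon^{7/4}$.

*Parabolic scales.* Split $V$ minus its $B$-term into three parts:

- the bilinear terms $W^{\rm m}$ with symbols $\xi_1$ and $\xi_2^2$, whose coefficients are scale invariant;
- a bilinear remainder $W^{\rm b}$, vanishing to order 3;
- the terms $W^{\rm h}$ with $r\ge2$.

By Lemma 4.2, the last two parts contract. Here the quartic terms gain $L^{-2}$ and the sextic terms at least $L^{-1}$, by part (b). If $W^{\rm h}=0$, the output is bilinear, and its symbol near zero is unchanged because $\mathcal C$ vanishes there. Therefore
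$$\|W^{\rm h}_{i+1}\|\le\tfrac12\|W_i^{\rm h}\|,\qquad\|W^{\rm b}_{i+1}\|\le\tfrac12\|W_i^{\rm b}\|+C(\|W_i^{\rm h}\|+\varepsilon^2),$$
while $|\Delta_i|$ and the increment of $W^{\rm m}$ are at most $C\|W_i^{\rm h}\|$. All these quantities stay below $C\varepsilon^{7/4}$, however many parabolic scales there are.

*Conical scales.* On entering the conical scale 0, the potential differs from the $B$-term by at most $C_\delta\varepsilon^{7/4}\le\varepsilon^{3/2}$. In particular $\|V_0\|\le C\varepsilon_1$. Since $C(\delta\varepsilon+\varepsilon^2)\le\varepsilon_1/4$, the bounds (4.3) propagate $|z|,\|W\|\le\varepsilon_1$ and prove the claim.

The momentum norms at least double at each step. So the map
$$(B_\sigma)\mapsto\Big(-\sum_{\sigma'\ge\sigma}\Delta_{\sigma'}\Big)$$
is a continuous self-map of a product of discs. By the Schauder–Tychonoff theorem it has a fixed point, and for this sequence the replacement of $B$ does nothing.

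It remains to show that the retraction does nothing either. Suppose it has not acted before the conical scale $j$, and consider $V_j$ before retraction. By (4.3), it satisfies the hypothesis of Lemma 5.2. Lemma 6.1 with $i=0$, together with (5.4) at the scale 0, shows that every $\mathbf u\in\mathcal P_j$ has
$$|u^+|+|u'^-|\le C\varepsilon_1|\mathbf u|.\tag{6.1}$$
Now choose $\mathbf u\in\mathcal P_j$ with $(u^-,u'^+)=(1,0)$, and then with $(u^-,u'^+)=(0,1)$, and use (5.4) at the scale $j$. We get $|y|+|\lambda|\le C\delta^{1/2}\varepsilon<\varepsilon$, as required. ∎

### 6.3. Sources

**Proposition 6.3.** *If the initial source weight $\varkappa$ is small enough, depending on $\beta$ and $\mathbf n$, then the $A$-dependent part of $V_j$ has norm at most $\varepsilon_1$ for all $j$. Moreover, there are a plane $\mathcal P$ on which (6.1) holds and a linear map $\Gamma:\mathcal P\to\mathbb C^2$ such that*
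$$\Big\|J_j(\mathbf u)-\Omega_0^{-1}\sum_x\Gamma(\mathbf u)\cdot A(x)\Big\|'\le C'(3/4)^j|\mathbf u|\qquad(\mathbf u\in\mathcal P).\tag{6.2}$$
*The map $\Gamma$ satisfies (5.5) with error $O(\varepsilon|\mathbf u||f|)$.*

*Proof.* At the bare scale, the $A$-dependent part has norm at most $C'\varkappa$. The same is true at the conical scale 0, as finitely many Lipschitz steps intervene.

From then on, only the sums of the kernels of degrees $(1,1)$ and $(0,2)$ fail to contract. By (5.3), they are given by $\varrho$ and $\Gamma$ of $J_j(f,f)$. Lemma 5.2 bounds these using only the flow at $A=0$, so they contribute at most $C'\varkappa$ to the norm. The rest contracts by $\frac14$, up to $\eta$ times the norm of the whole $A$-dependent part. By induction, that norm stays below $C'\varkappa$.

Let $\mathcal P$ be a subsequential limit of the planes $\mathcal P_j$. The bounds of Lemma 6.1, now with sources, pass to the limit. By (4.6) and (5.2), the increments of $\Gamma(J_j(\mathbf u))$ are $O((3/4)^j)$. This gives the limit $\Gamma(\mathbf u)$ and the bound (6.2). ∎

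## 7. Concluding Theorem 1 and Corollary 2

### 7.1. The flow on the torus

Run the steps on the twisted torus, using the planar values of $z$, and call the resulting potentials $\tilde V_j$. Let $j_*$ be the last $j$ with $L^j\le N/100$. All estimates below are uniform in $\theta$, and sources have mean zero.

**Lemma 7.1.** *For $j\le j_*$, the potential $\tilde V_j$ differs from the periodization of $V_j$ by at most $(C\varepsilon+C'L^{-j})(L^j/N)^4$. For sources allowed at the scale $j$,*
$$Z(\theta,A)=e^{\mathfrak e_j|\mathbb T_N|+O(\varepsilon)}\det K_\theta\,\langle e^{\tilde V_j}\rangle_{\chi/K}.$$
*Here $\mathfrak e_j$ does not depend on $\theta$, the error $O(\varepsilon)$ does not depend on $A$, and $\Omega_j|\mathfrak e_{j+1}-\mathfrak e_j|\le C$.*

*Proof.* The large polymers are exponentially small in $\sqrt N$. So by Lemma 4.1, the discrepancy at the conical scale 0 is at most $C'N^{-4}$. Each further step multiplies it by at most $C_0L\le L^2$ and adds $C\varepsilon(L^j/N)^4$. This proves the first bound.

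The number $\mathfrak e_j$ collects the planar constants and the integrals of $\log(1+z\chi)$. The errors in these per unit area obey the same bound, using Poisson summation for the latter. Multiplying by the area $(N/L^j)^2$ and summing over $j$ gives $O(\varepsilon)+o(1)$. ∎

Let $Z[O]$ denote the integral of Lemma 7.1 with an additional factor $O$. It is unchanged when $O$ is transported by $\mathcal L$, constants included. Set
$$\mathcal N=\big|e^{\mathfrak e_{j_*}|\mathbb T_N|}\big|\max_\theta|\det K_\theta|.$$

We need one fact about free dimers, due to Kenyon, Sun and Wilson [13, Theorems 3 and 4]. Consider a periodic bipartite planar dimer model whose characteristic polynomial has two distinct conjugate zeros on the unit torus. On large tori, the two winding numbers of the height function are asymptotically a discrete Gaussian. Its center is given by the slope, that is, by the gradient of the free energy. Its covariance depends only on the conformal shape of the torus, measured with the Hessian of $|K|^2$ at a zero.

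**Lemma 7.2.**

(a) *Suppose $j\le j_*$, $N/L^j\le\mathsf R$, and $\|A\|_\infty\le\varkappa$ at the scale $j$. Then $|Z|\le C(\mathsf R)\mathcal N$ and $|Z[O]|\le C(\mathsf R)\mathcal N\|O\|$ for every insertion $O$ at that scale, where $\|O\|$ includes the constant term per unit area.*

(b) *For $N$ large, $|Z_\star(0)|\ge\mathcal N/C$.*

*Proof.* (a) Only $C(\mathsf R)$ modes lie in the support of $\chi$, so the integrand is a polynomial in boundedly many variables. The expectation of a monomial is zero or a product of $\chi/K$ over distinct modes. It therefore suffices to show that $e^{\Xi(\theta)}\le C(\mathsf R)\max|\det K_{\theta'}|$, where
$$\Xi(\theta)=\sum_k\tfrac12\log(|K|^2+E^2\chi)(k)$$
is summed over the twisted momenta.

In the coordinate $\xi$ of the scale $j$, the fourth derivatives of the summand have $L^1$ norm at most $C+o(1)$. By Poisson summation, $\Xi$ varies by at most $C$ with $\theta$. Finally, for a twist whose momenta stay at distance $1/\mathsf R$ from $\pm p$, we have $e^\Xi\le C(\mathsf R)|\det K_\theta|$.

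(b) Apply (a) at $j_*$ to $e^{\tilde V}-1$. This gives
$$\big|Z(\theta,0)-e^{\mathfrak e_{j_*}|\mathbb T_N|}\det K_\theta\big|\le C\varepsilon\mathcal N.$$
The Fourier coefficients of $\det K_\theta$ are, up to sign, the weights of the flux sectors of the domino model. Their total is at least $\max|\det K_\theta|$.

By (1.1) and (3.3), the conformal shape of the torus tends to a square. By Lemma 3.1 and (1.1), the winding numbers of our sector are within 1 of the center. So by [13], our sector carries at least an absolute fraction of the total weight. Since $\varepsilon$ is small, the claim follows. ∎

### 7.2. Linear response

Fix $q\ne0$ and $f\in\mathbb C^2$. By (6.1), there are unique $\alpha_\pm=O(|f|/|q|)$ such that
$$\mathbf u=(f-\alpha_+q,\ f-\alpha_-q)\in\mathcal P.$$
Define $Q_q(f,f')=\Gamma(\mathbf u)\cdot f'$.

To leading order, $u^+=u'^-=0$. With $f\wedge q=f_1q_2-f_2q_1$, this gives $u^-=2i(f\wedge q)/q^+$ and $u'^+=-2i(f\wedge q)/q^-$. So by (5.5),
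$$Q_q(f,f')=\frac{(f\wedge q)(f'\wedge q)}{\pi|q|^2}+O(\varepsilon|f||f'|).\tag{7.1}$$
Exactly, $\mathbf u\in\mathcal P$ is determined by the two linear equations $u\wedge q=u'\wedge q=f\wedge q$. By Cramer's rule,
$$Q_q(f,f')=(f\wedge q)\,\mathsf B(q,f')/\mathsf D(q),\tag{7.2}$$
where $\mathsf B$ is bilinear and $\mathsf D$ is a quadratic form that does not vanish for $q\neq0$.

**Lemma 7.3.** *Fix $\mathsf R$ and $\eta'>0$. Let $q$ be a sufficiently small nonzero element of the dual lattice, and let $j\le j_*$ satisfy $1/\mathsf R\le|q|_j\le\frac12$. Then, for sources allowed at the scale $j$,*
$$\partial_AZ[fe^{iq\cdot x}]=\Big(\Omega_0^{-1}\sum_xe^{iq\cdot x}Q_q(f,A(x))\Big)Z+Z[O],$$
*where $O$ is an insertion of momentum $q$ at that scale with $\|O\|'\le\eta'|f|$.*

*Proof.* Let $i=j-r$, with $r$ to be chosen. By Lemma 5.1(a), the left side equals $Z[O_i]$, where
$$O_i=\partial_A\tilde V_i[fe^{iq\cdot x}]+\sqrt{-1}\sum_\omega\alpha_\omega\,\mathcal I(\tilde V_i;e^{iq\cdot x}\mathbf 1_\omega).$$
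Replace $\tilde V_i$ by the periodization of the neutral part $V_i^0$. By Lemma 7.1 and (4.4), this costs at most $C'|f|\big(2^{-i}+(L^i/N)^4\big)/|q|_i$ in $\|\cdot\|'$.

Next, in each term, Taylor expand $e^{iq\cdot x}$ about the position of a leg, averaging over the choice of leg. We expand to order zero in the first term of $O_i$, and to order one in the others. In the latter, the zeroth order vanishes, because $\mathcal I(V_i^0;\mathbf 1_\omega)=0$ by neutrality. By (5.3), the result is $J_i(\mathbf u)$ with that leg multiplied by $e^{iq\cdot x}$, up to an error $C'|f||q|_i$.

By (6.2), and since $L^i/N\le|q|_i$, the insertion $O_i$ equals the stated field-independent term up to
$$C'|f|\big((3/4)^i+|q|_i+2^{-i}/|q|_i\big).$$
Now transport $O_i$ to the scale $j$. The field-independent term is unchanged, and by (4.5) the error grows by at most $C_0^r$. Since $L^{-r}/\mathsf R\le|q|_i\le L^{-r}$, the final error is at most
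$$C'|f|\big((C_0/L)^r+o(1)\big),$$
where $o(1)\to0$ as $q\to0$ with $r$ fixed. Take $r$ large. ∎

### 7.3. The Gaussian limit

Let $A=\sum_qf_qe^{iq\cdot x}$ be a real source with a fixed finite set of nonzero modes, so that $Nq$ converges to a point of $2\pi\mathbb Z^2$ for each mode. Suppose that each $Nf_q$ converges.

Choose $j$ at a bounded distance from $j_*$ such that all modes have $|q|_j\le\frac12$. For $|t|\le t_0$, where $t_0>0$ does not depend on $N$, Lemmas 7.2(a) and 7.3 give
$$\frac{d}{dt}Z(\theta,tA)=t\,\mathsf s^2Z(\theta,tA)+o(\mathcal N),\qquad\mathsf s^2=\lim N^2\sum_qQ_q(f_q,f_{-q}).$$
Take the Fourier coefficient in $\theta$ and integrate in $t$. By Lemma 7.2(b) and (2.3),
$$\mathbb E\,e^{t\langle A,\mathsf m\rangle}\to e^{t^2\mathsf s^2/2}\qquad(|t|\le t_0).\tag{7.3}$$

It remains to identify $Q$. Adding a lattice gradient to $A$ does not change $Z$. Applying Lemma 7.3 with $A$ a gradient of momentum $-q$ therefore gives $Q_q(f,q)=0$ for all nonzero $q\in\mathbb Z^2$. So the form $\mathsf B$ in (7.2) is antisymmetric, and
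$$Q_q(f,f')=(f\wedge q)(f'\wedge q)/\Lambda(q)$$
for a quadratic form $\Lambda$. It is real because $\mathsf s^2$ is real. By (7.1), $\Lambda(q)=\pi|q|^2(1+O(\varepsilon))$.

Take $f\perp q$. Summation by parts shows that, for $A=fe^{iq\cdot x}$, the variable $\langle A,\mathsf m\rangle$ equals $\sum_xe^{iq\cdot x}h^\circ(x)$ times $\pm i\Omega_0^{-1}(f\wedge q)(1+O(|q|))$. Since $|\mathbb T_N|\sim\Omega_0N^2$, the limit (7.3) proves Theorem 1 for trigonometric polynomials.

### 7.4. The variance

Let $S(q)=\mathbb E\big|\sum_xe^{iq\cdot x}h^\circ(x)\big|^2/(\Omega_0|\mathbb T_N|)$.

**Lemma 7.4.** *We have $S(q)\Lambda(q)\to1$ as $q\to0$, uniformly in $N$. Also, $\mathbb E\,\mathsf m(e)^2\le C'$.*

*Proof.* Let $j\le j_*$ be the last scale with $|q|_j\le\frac12$. Differentiate the identity of Lemma 7.3 at $A=0$ in the direction $f'e^{-iq\cdot x}$. The main term is $N^2Q_q(f,f')Z$, up to a factor $1+o(1)$. The error is $Z[O_0+O_1O_2]$, where $O_0,O_1,O_2$ have momenta $0,q,-q$ and
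$$\|O_0\|+\|O_1\|\|O_2\|\le C'\eta'L^{2j}|f||f'|,$$
with the constant term of $O_0$ included.

Continue the flow at $A=0$. Treat $O_1,O_2$ as the first derivatives of the potential in two parameters, and $O_0$ as the mixed second derivative. After boundedly many steps the norm of $q$ exceeds 8, so the bilinear terms of $O_1$ and $O_2$ vanish. From then on, Lemmas 4.1 and 4.2 show that in each step:

- the norms of $O_1$ and $O_2$ grow by a factor at most $C_0$;
- the nonconstant part of $O_0$ grows by a factor at most $C_0L$, plus $C\|O_1\|\|O_2\|$;
- the constant term of $O_0$ per unit area is multiplied by $L^2$, plus $C$ times the preceding quantities.

Since $C_0L$ and $C_0^2$ are less than $L^2/2$, everything is at most $C'\eta'L^{2j_*}|f||f'|$ at the scale $j_*$. Lemma 7.2 now bounds the error by $C'\eta'N^2|f||f'||Z_\star(0)|$. This proves the first claim.

For the second, multiply the weights by $\exp(t\sum_e\mathsf m(e)^2)$ and differentiate the bare potential at $t=0$. By Proposition 2.4, this gives an insertion $O_0$ of momentum zero and finite norm. The same argument, with $O_1=O_2=0$, gives $\mathbb E\sum_e\mathsf m(e)^2\le C'N^2$. Translation invariance concludes the proof. ∎

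*Proof of Theorem 1 and Corollary 2.* By Lemma 7.4, there is $q_0>0$ such that $S(q)\le C'/|q|^2$ for $|q|\le q_0$. By Parseval's identity for $\nabla h^\circ$, we also have
$$N^{-2}\sum_{|q|\ge q_0}S(q)\le C'(q_0)\qquad\text{for every }q_0>0.$$
These two bounds extend Theorem 1 from trigonometric polynomials to all smooth $f$. Finally,
$$\operatorname{Var}\big(h^\circ(x)-h^\circ(0)\big)=\frac{\Omega_0}{|\mathbb T_N|}\sum_{q\ne0}|1-e^{iq\cdot x}|^2S(q).$$
The modes with $|q|\ge q_0$ contribute $O(1)$. By Lemma 7.4, the others contribute $\log|x|/(\pi\sqrt{\det\Lambda})+O(1)$, up to a factor that tends to 1 as $q_0\to0$. This proves Corollary 2. ∎
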